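\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hto}{\xrightarrow{\,h\,}}

\begin{document}
\title[Sharp propagation of smallness]{Subharmonicity of the logarithm and sharp propagation of smallness for elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ solve $\dv(\sigma\nabla u)=0$ in a ball of $\R^n$. We find the property of $\log|u|$ and $\log|\nabla u|$ that replaces the subharmonicity of $\log|f|$ for holomorphic $f$. The normalized logarithms form a compact family, and their limits are subsolutions of one explicit degenerate elliptic equation. For a generic smooth $\sigma$, every subsolution is such a limit. This identifies the best exponent in the three spheres theorem for wild sets with a nonlinear harmonic measure.

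For general equations $\dv(A\nabla u)=0$ with Lipschitz coefficients we characterize the compact sets from which smallness propagates at all small scales. The only obstruction is flatness, and such sets may have arbitrarily small Hausdorff dimension.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the inequality
\begin{equation}\label{eq:main}
\sup_K w\le C\big(\sup_E w\big)^\gamma\big(\sup_B w\big)^{1-\gamma}.
\end{equation}
Here $B$ is the unit ball of $\R^n$, $n\ge2$, $K\subset B$ is a closed ball and $E\Subset B$. The function $u$ is a real solution of $\dv(A\nabla u)=0$ in $B$, and $w$ stands for either $|u|$ or $|\nabla u|$. Logunov and Malinnikova \cite{LM} proved that, for Lipschitz $A$, the inequality holds with some $\gamma>0$ when the Hausdorff dimension of $E$ exceeds $n-1$. Two questions remain. What is the true value of $\gamma$? Which sets $E$ really have to be excluded?

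For the modulus of a holomorphic function on the disc both answers are classical. The best exponent is given by harmonic measure, and it is positive exactly when $E$ has positive capacity. The reason is that $\log|f|$ is subharmonic, and that every subharmonic function is a limit of functions $\tau^{-1}\log|f|$. The paper \cite{LM} begins by observing that nothing of this kind is known for real solutions of elliptic equations in higher dimensions. We supply an analog of both facts.

\subsection{The logarithm of a solution.}
For a smooth function $\phi$ with nonzero gradient, put $\nu=\nabla\phi/|\nabla\phi|$ and
\begin{equation}\label{eq:F}
F[\phi]=\nabla^2\phi(\nu,\nu)+\max_{e\perp\nu,\ |e|=1}\nabla^2\phi(e,e).
\end{equation}
Thus $F[\phi]\ge0$ means that the Laplacian of $\phi$ along some two-dimensional plane containing the gradient is nonnegative. When $n=2$, $F$ is the Laplacian.

Consider the equation
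\begin{equation}\label{eq:iso}
\dv(\sigma\nabla u)=0
\end{equation}
with a positive Lipschitz function $\sigma$. We show that the functions $\tau_j^{-1}\log w_j$, with $w_j\le1$ and $\tau_j\to\infty$, converge along a subsequence to a viscosity solution of $F[\phi]\ge0$. Our main result is the converse: \emph{for a generic smooth $\sigma$, every nonpositive viscosity solution of $F[\phi]\ge0$ arises in this way.} So no further restriction on the limits can hold for all smooth equations.

\subsection{The best exponent.}
The operator $F$ has its own harmonic measure $\omega(K,E)$, defined in \eqref{eq:omega}. For generic smooth $\sigma$ and any compact $E$, inequality \eqref{eq:main} fails when $\gamma>\omega(K,E)$. For every Lipschitz $\sigma$ it holds when $\gamma<\omega(K,E)$, provided that $E$ is diffuse in the sense of the next subsection. An equally sharp statement holds for arbitrary sets of positive measure. This is the two constants theorem for \eqref{eq:iso}.

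\subsection{Sets of small dimension.}
Call a set $d$-diffuse if in no small ball centered on it is the set close to a $d$-dimensional plane. For every equation with Lipschitz coefficients, a scale invariant form of \eqref{eq:main} holds for $w=|u|$ \emph{if and only if} $E$ is $(n-1)$-diffuse. For $w=|\nabla u|$ the criterion is the same with $n-2$ in place of $n-1$.

For example, smallness of solutions propagates from a self-similar set precisely when the set does not lie in a hyperplane. There are even sets of dimension zero for which \eqref{eq:main} holds for all equations with Lipschitz coefficients.

\subsection{Earlier work.}
For analytic coefficients, propagation of smallness from wild sets is due to Nadirashvili \cite{N}; see also \cite{M}. In that setting one can pass to holomorphic extensions, and sets of small dimension are known to work; see \cite{GLMO} for an application to the heat equation. For non-analytic coefficients the reference is \cite{LM}, where gradients are also treated, for sets of dimension above $n-1-c(n)$. Foster and Gallegos \cite{FG} reached $n-2$ for gradients of harmonic functions. The planar case is studied in \cite{Fo,Z}. Diffuse sets come from Diophantine approximation \cite{BFKRW} and from the Markov inequality for polynomials \cite{JSW}.

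The condition $F[\chi]<0$ is H\"ormander's condition on a Carleman weight \cite[Ch.~28]{H}, and Lemma \ref{l:carleman} is his estimate in another language. The borderline case, with equality on every plane containing the gradient, is that of the limiting Carleman weights of \cite{KSU}. Theorem \ref{th:comp} is modelled on \cite[Theorem 4.1.9]{H}. Lemma \ref{l:poles} is a relative of Logunov's simplex lemma \cite{L}, and halving the doubling index is the strategy of \cite{L,LM}.

The converse uses complex phases, as in H\"ormander's work on non-solvability, and a comparison argument of Barles and Busca \cite{BB}. Making an approximate solution exact by changing the coefficients is an old device in non-uniqueness constructions \cite{P,AB}. The recent smooth counterexamples to Yau's nodal bound \cite{O} show how flexible smooth coefficients are, and they suggested looking for such a converse.

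\textbf{What is used.} Besides standard elliptic and viscosity theory \cite{CIL}, we rely only on the inequalities of Section \ref{sec:doubling}.

\subsection{Open questions.}
Our answers are incomplete in two respects. First, for compact sets that are not diffuse we prove only that the condition $\omega(K,E)>0$ is necessary. In particular, Theorem \ref{th:diffuse} complements the Hausdorff content theorems of \cite{LM} and does not contain them.

\textbf{Question 1.} Does $\omega(K,E)>0$ imply \eqref{eq:main} for $w=|\nabla u|$, for every compact $E$?

Second, the converse is proved only for equation \eqref{eq:iso}. The obstacle is Lemma \ref{l:approx}, which uses translations.

\textbf{Question 2.} Does Theorem \ref{th:conv} hold for $\dv(\sigma A\nabla u)=0$ with any fixed smooth $A$, when $F$ is computed in the metric $A^{-1}$?

\section{Preliminaries}

Throughout, $A$ is a symmetric uniformly elliptic matrix with Lipschitz entries, and $B(x,r)$ is an open ball. We put
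\[
d=n-1\quad\text{if } w=|u|,\qquad d=n-2\quad\text{if } w=|\nabla u|.
\]
Every statement about $w$ is asserted in both cases.

\subsection{$F$-subharmonic functions}
For $p\ne0$ and a symmetric matrix $X$, let $F(p,X)$ be the maximal trace of $X$ on a two-dimensional subspace containing $p$. This function is continuous, it is nondecreasing in $X$, and $F[\chi]=F(\nabla\chi,\nabla^2\chi)$. Wherever the gradients are nonzero,
\begin{align}
F[G(\chi)]&=G'(\chi)F[\chi]+G''(\chi)|\nabla\chi|^2\quad\text{if } G'>0,\label{eq:chain}\\
F[G(\log|x|)]&=|x|^{-2}G''(\log|x|).\label{eq:radial}
\end{align}
An upper semicontinuous function $\phi$ with values in $[-\infty,\infty)$ is \emph{$F$-subharmonic} if $F[\chi](x)\ge0$ whenever $\chi$ is smooth, $\nabla\chi(x)\neq0$, and $\phi-\chi$ has a finite local maximum at $x$.

We write $\phi_j\hto\phi$ if the following two conditions hold at each point $x$:
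\begin{itemize}
\item $\limsup\phi_j(x_j)\le\phi(x)$ for every sequence $x_j\to x$;
\item $\phi_j(x_j)\to\phi(x)$ for some sequence $x_j\to x$.
\end{itemize}
This is the usual convergence of hypographs. It is metrizable, and every sequence of upper semicontinuous functions that is locally bounded above has a convergent subsequence. Limits of $F$-subharmonic functions are $F$-subharmonic \cite[Section 6]{CIL}. If $\chi$ is continuous and $\phi<\chi$ on a compact set, then $\phi_j<\chi-\delta$ there for some $\delta>0$ and all large $j$.

The harmonic measure associated with $F$ is
\begin{equation}\label{eq:omega}
\omega(K,E)=\inf\big\{-\max_K\phi\big\},
\end{equation}
where the infimum is over all $F$-subharmonic $\phi\le0$ in $B$ such that $\phi\le-1$ on $E$. It lies in $[0,1]$ and increases with $E$.

\subsection{Doubling index}\label{sec:doubling}
Let $u$ be a solution in $B(x,2r)$, where $r\le1$ and $w\not\equiv0$. Put
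\[
N(x,r)=\log\frac{\sup_{B(x,2r)}w}{\sup_{B(x,r)}w}.
\]
There is a constant $C_0$, depending only on $n$ and on the ellipticity and Lipschitz constants, with the following properties. If $0<\rho\le r/4$, $|y-x|\le r/2$, and $E\subset B(x,r)$ has positive measure, then
\begin{align}
N(x,\rho)&\le C_0(N(x,r)+1),\label{eq:mon}\\
\sup_{B(y,\rho)}w&\ge(\rho/r)^{C_0(N(x,r)+1)}\sup_{B(x,r)}w,\label{eq:low}\\
\sup_{B(x,r)}w&\le\big(2|B(x,r)|/|E|\big)^{C_0(N(x,r)+1)}\sup_Ew.\label{eq:remez}
\end{align}
The first two are standard consequences of the monotonicity of the frequency \cite{GL}; see \cite[Sections 2.3 and 5.2]{LM}. The third is the Remez inequality of \cite[Lemmas 4.2 and 5.3]{LM}. We also use the ordinary three spheres theorem, which gives \eqref{eq:main} with some $\gamma>0$ when $E$ is a ball.

\subsection{Diffuse sets}
A closed set $E$ is \emph{$(d,\beta)$-diffuse at radius $r$} if for every $x\in E$ and every affine $d$-plane $V$ there is $y\in E$ with
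\[
|y-x|\le r,\qquad \dist(y,V)\ge\beta r.
\]
It is \emph{$d$-diffuse} if this holds for one $\beta>0$ and all small $r$. The first property passes to local Hausdorff limits. The second is preserved by invertible linear maps, and $(n-1)$-diffuse sets are $(n-2)$-diffuse.

The closure of a bounded Lipschitz domain is $(n-1)$-diffuse. A self-similar set that does not lie in a $d$-plane is $d$-diffuse, because each small ball centered on it contains a similar copy of it of comparable size.

\subsection{Formulation of the results}

\begin{theorem}\label{th:comp}
Let $\sigma$ be a positive Lipschitz function on $\overline B$. Let $u_j$ solve \eqref{eq:iso} in $B$ with $w_j\le1$, and let $\tau_j\to\infty$. Then, along a subsequence,
\[
\phi_j:=\tau_j^{-1}\log w_j\hto\phi,
\]
where $\phi$ is $F$-subharmonic. Unless $\phi\equiv-\infty$, the convergence also holds in $L^p_{\rm loc}(B)$ for every $p<\infty$.
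\end{theorem}

\begin{theorem}\label{th:conv}
The space of positive functions in $C^\infty(\overline B)$ contains a dense $G_\delta$ set $\G$ with the following property. If $\sigma\in\G$ and $\phi\le0$ is $F$-subharmonic in $B$, then there are solutions $u_j$ of \eqref{eq:iso} and numbers $\tau_j\to\infty$ such that $w_j\le1$ and $\tau_j^{-1}\log w_j\hto\phi$.
\end{theorem}

Let $E^*$ denote the set of Lebesgue density points of $E$.

\begin{theorem}\label{th:two}
Consider inequality \eqref{eq:main} for solutions of \eqref{eq:iso}, with $\sigma$ as in Theorem \ref{th:comp} and $0<\gamma\le1$.
\begin{itemize}
\item[(i)] If $E$ is nonempty, compact and $d$-diffuse, then $\omega(K,E)>0$, and the inequality holds for every $\gamma<\omega(K,E)$.
\item[(ii)] If $E$ is measurable and $|E|>0$, then $\omega(K,E^*)>0$. For every $\gamma<\omega(K,E^*)$ there is $\delta>0$ such that the inequality holds, with one constant, for all $E'\subset E$ with $|E\setminus E'|<\delta$.
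\item[(iii)] If $\sigma\in\G$ and $E$ is any compact subset of $B$, then the inequality fails for every $\gamma>\omega(K,E)$.
\end{itemize}
\end{theorem}

Part (iii) shows that the threshold in (i) is exact. Applied to compact subsets of $E\cap E^*$, it shows the same for (ii).

\begin{theorem}\label{th:diffuse}
Let $A$ be as above and let $E\subset B$ be compact. The following are equivalent.
\begin{itemize}
\item[(a)] $E$ is $d$-diffuse.
\item[(b)] There are $C,r_0>0$ such that for all $x\in E$, all $r\le r_0$ and all solutions of $\dv(A\nabla u)=0$ in $B(x,2r)$ with $w\not\equiv0$,
\[
\sup_{B(x,r)}w\le e^{C(N(x,r)+1)}\sup_{E\cap B(x,r)}w.
\]
\end{itemize}
\end{theorem}

By the definition of $N(x,r)$, statement (b) is \eqref{eq:main} for the balls $B(x,r)\subset B(x,2r)$, with $\gamma=1/(1+C)$. Together with the three spheres theorem, it gives \eqref{eq:main} with some $\gamma>0$ for every nonempty compact $d$-diffuse set.

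\section{Auxiliary lemmas}

\subsection{Limits of logarithms}

\begin{lemma}\label{l:carleman}
Let $\Omega\subset\R^n$ be a domain. Suppose that $A_j\to I$ in $W^{1,\infty}(\Omega)$, that the vector fields $b_j$ are uniformly bounded, and that
\[
L_ju_j:=\dv(A_j\nabla u_j)+b_j\cdot\nabla u_j=0.
\]
If $w_j\le1$, $\tau_j\to\infty$ and $\tau_j^{-1}\log w_j\hto\phi$, then $\phi$ is $F$-subharmonic.
\end{lemma}

\begin{proof}
Suppose that $\phi-\chi$ has a local maximum $0$ at $x_0$, while $\nabla\chi(x_0)\neq0$ and $F[\chi](x_0)<0$. Adding $|x-x_0|^4$ to $\chi$, we make the maximum strict. Put $H=\nabla^2\chi$ and $\nu=\nabla\chi(x_0)/|\nabla\chi(x_0)|$. Since $F[\chi](x_0)<0$, there is a constant $\mu$ such that $\kappa=\Delta\chi-\mu$ satisfies
\begin{equation}\label{eq:kappa}
2\max_{e\perp\nu,\ |e|=1}H(e,e)<\kappa<-2H(\nu,\nu)\quad\text{at }x_0.
\end{equation}

We first prove a Carleman estimate. Let $v\in H^2$ be supported in a small fixed ball around $x_0$. Write $\tau=\tau_j$, $X=A_j\nabla\chi$, and
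\[
Sv=\dv(A_j\nabla v)+\tau^2(X\cdot\nabla\chi)v,\qquad Tv=2X\cdot\nabla v+\mu v.
\]
Then
\[
e^{-\tau\chi}L_j(e^{\tau\chi}v)=Sv+\tau Tv+O(|\nabla v|+\tau|v|).
\]
Integration by parts, which involves only first derivatives of $A_j$, gives
\begin{multline*}
\int Sv\,Tv=\int\big(\kappa|\nabla v|^2-2H(\nabla v,\nabla v)\big)
-\tau^2\int\big(\kappa|\nabla\chi|^2+2H(\nabla\chi,\nabla\chi)\big)v^2\\
+o(1)\int\big(|\nabla v|^2+\tau^2v^2\big).
\end{multline*}
By \eqref{eq:kappa}, for large $j$ the right side is at least
\[
c\big(\|\nabla v\|^2+\tau^2\|v\|^2\big)-C\|X\cdot\nabla v\|^2.
\]
Moreover,
\[
\|Sv+\tau Tv\|^2\ge2\tau\int Sv\,Tv+\tau^2\|Tv\|^2,\qquad
\|X\cdot\nabla v\|^2\le\|Tv\|^2+C\|v\|^2.
\]
Hence, for large $j$,
\begin{equation}\label{eq:carl}
\tau\|\nabla v\|^2+\tau^3\|v\|^2\le C\|e^{-\tau\chi}L_j(e^{\tau\chi}v)\|^2.
\end{equation}

Let $w=|u|$. Fix a small $r$ and put $\Sigma=\{r\le|x-x_0|\le4r\}$. As $\phi<\chi$ on $\Sigma$, there is $\delta>0$ such that, for large $j$,
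\begin{equation}\label{eq:shell}
|u_j|\le e^{\tau(\chi-\delta)}\quad\text{on }\Sigma.
\end{equation}
Interior estimates in balls of radius $1/\tau$ give the same bound, multiplied by $C\tau$, for $\nabla u_j$ on $\{2r\le|x-x_0|\le3r\}$. Apply \eqref{eq:carl} to $v=e^{-\tau\chi}\eta u_j$, where $\eta=1$ on $B(x_0,2r)$ and $\eta=0$ off $B(x_0,3r)$. We get
\[
\|e^{-\tau\chi}u_j\|_{L^2(B(x_0,2r))}\le Ce^{-\delta\tau}.
\]
By interior estimates again, $|u_j|+|\nabla u_j|\le\tau^Ce^{\tau(\chi-\delta)}$ on $B(x_0,r)$. Thus $\phi(x_0)\le\chi(x_0)-\delta$, a contradiction.

Let $w=|\nabla u|$, and put $y=x_0-8r\nu$. For small $r$, the function $\chi$ strictly increases along the segment from $y$ to any $x\in\Sigma$. Hence $\phi<\chi(x)$ on this whole segment, including its end $x$. By compactness and integration of $\nabla u_j$, the solutions $u_j-u_j(y)$ satisfy \eqref{eq:shell}. The previous paragraph applies to them.
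\end{proof}

\subsection{Logarithmic convexity}
Write $M(x,r)=\max\{\phi(y):|y-x|\le r\}$.

\begin{lemma}\label{l:convex}
Let $\phi\not\equiv-\infty$ be $F$-subharmonic in a domain. Then $M(x,r)$ is finite, it is attained on the sphere $|y-x|=r$, and it is convex in $\log r$. Near a point of local maximum, $\phi$ is constant.
\end{lemma}

\begin{proof}
Put $m(s)=\max_{|y-x|=e^s}\phi$. Suppose that an affine function $l$ majorizes $m$ at the ends of an interval but not inside it. Fix a small $\varepsilon>0$ and set $G_a(s)=l(s)+as-\varepsilon s^2$. For all small $|a|$, the function $m-G_a$ attains its maximum at an interior point $s(a)$, and $s(a)$ is nonincreasing in $a$. By \eqref{eq:radial} we must have $G_a'(s(a))=0$. But then $s(a)$ is strictly increasing in $a$, a contradiction.

So $m$ is convex. It is bounded above as $s\to-\infty$, hence nondecreasing. Also $\phi(x)\le m(-\infty)$, since otherwise $\phi-\chi$ would have a local maximum at $x$ for every smooth $\chi$. Thus $M(x,e^s)=m(s)$.

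If $M(x,r)=-\infty$ for one $r$, convexity gives the same for all larger balls in the domain. By connectedness this would force $\phi\equiv-\infty$.

Finally, let $x_0$ be a local maximum and let $y$ be close to $x_0$. Then $M(y,r)=\phi(x_0)$ on an interval of radii beginning at $|y-x_0|$. By convexity and monotonicity the same holds for all smaller radii. So $\phi(y)=\phi(x_0)$.
\end{proof}

In particular, the \emph{Lelong number}
\[
\theta(x)=\lim_{r\to0}\frac{M(x,r)}{\log r}
\]
exists and is finite. It is the infimum of the slopes of $M(x,r)$ as a function of $\log r$.

\subsection{Main tool}
The function $\log\dist(x,V)$, where $V$ is an $(n-2)$-plane, is $F$-subharmonic. The next lemma says that strong poles cannot be spread out more than this.

\begin{lemma}\label{l:poles}
Let $\phi\not\equiv-\infty$ be $F$-subharmonic in a domain, and let $Z$ be a closed $(n-2)$-diffuse set. If an open subset $U$ of the domain meets $Z$, then $\inf_{Z\cap U}\theta=0$.
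\end{lemma}

\begin{proof}
Suppose that the infimum is positive, and normalize it to be $1$. Choose $z_k\in Z\cap U$ with $\theta(z_k)\le1+1/k$. Then choose $r_k\to0$ so that $B(z_k,2kr_k)\subset U$ and the slopes of $M(z_k,r)$ lie in $[1,1+2/k]$ for $r\le kr_k$. Along a subsequence,
\[
\phi(z_k+r_kx)-M(z_k,r_k)\hto\psi(x).
\]
The limit $\psi$ is $F$-subharmonic in $\R^n$. It satisfies $\psi\le\log|x|$, with equality at some point of every sphere centered at the origin.

The sets $(Z-z_k)/r_k$ are uniformly diffuse. So their limit contains linearly independent vectors $y_1,\dots,y_{n-1}$ with $|y_i|\le1$. At the points of $Z\cap U$ all slopes of $M$ are at least $1$. Comparing the radius $|x-y_i|$ with a large radius $R$, we get
\[
\psi(x)\le\log(R+1)-\log\frac R{|x-y_i|}.
\]
Let $R\to\infty$ to obtain $\psi(x)\le\log|x-y_i|$.

Consequently $x\cdot y_i\le1/2$ on the contact set
\[
\Gamma=\{x\ne0:\psi(x)=\log|x|\}.
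\]
Choose coordinates $x=(x',x_n)$ so that the $y_i$ span $\{x_n=0\}$. On $\Gamma$ we have $|x\cdot y_i|\le1-x\cdot y_i$. Summing over $i$, we find a linear function $\ell$ and a constant $C_1$ such that
\[
\ell(x)\ge4|x'|-C_1\quad\text{on }\Gamma.
\]
For a large $R$ define
\[
h(x)=\frac{\ell(x)}{|x|}+\frac{x_n^2}{|x|^2}+\frac14\log^2\frac{|x|}R.
\]
Let $\Pi$ be a two-dimensional subspace, with polar angle $t$. On $\Pi$ the first term of $h$ equals $a\cos(t-t_0)$, and the second equals $b^2\cos^2(t-t_1)$ with $|b|\le1$. Hence, at $x\in\Gamma\cap\Pi$, the Laplacian along $\Pi$ satisfies
\begin{equation}\label{eq:hneg}
|x|^2\Delta_\Pi h=-\frac{\ell(x)}{|x|}+2b^2-\frac{4x_n^2}{|x|^2}+\frac12\le-\frac32+\frac{C_1}{|x|}.
\end{equation}
Here we used $2b^2-4x_n^2/|x|^2\le-2+4|x'|/|x|$.

For $\varepsilon>0$, the function $\psi-\log|x|-\varepsilon h$ attains its maximum over $\R^n\setminus\{0\}$ at some point $x_\varepsilon$. Compare with a point of $\Gamma$ on the sphere $|x|=R$. This gives $h(x_\varepsilon)\le C$, with $C$ independent of $R$ and $\varepsilon$, and $\psi(x_\varepsilon)-\log|x_\varepsilon|\to0$ as $\varepsilon\to0$. So, along a subsequence, $x_\varepsilon\to x_*\in\Gamma$ with $|x_*|\ge cR$.

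Since $\psi$ is $F$-subharmonic, the Hessian of $\log|x|+\varepsilon h$ at $x_\varepsilon$ has nonnegative trace on some plane $\Pi_\varepsilon$ containing the gradient of this function. The angle $\alpha$ between $x_\varepsilon$ and $\Pi_\varepsilon$ is $O(\varepsilon)$. The trace of $\nabla^2\log|x|$ on $\Pi_\varepsilon$ is $2|x_\varepsilon|^{-2}\sin^2\alpha=O(\varepsilon^2)$. Divide by $\varepsilon$ and pass to the limit. We get $\Delta_\Pi h(x_*)\ge0$ for a subspace $\Pi\ni x_*$. For large $R$ this contradicts \eqref{eq:hneg}.
\end{proof}

\section{Propagation of smallness}

\subsection{Decay of the doubling index}
In the next two lemmas $x\in E$, and $u$ solves $\dv(A\nabla u)=0$ in $B(x,2r)$ with $w\not\equiv0$. The constants depend on $n$, on the ellipticity and Lipschitz constants, and on the parameters named in the statements.

\begin{lemma}\label{l:drop}
For $\beta,\varepsilon>0$ there is $R\ge4$ with the following property. Suppose that $r\le1/R$, that $E$ is $(d,\beta)$-diffuse at all radii in $[r/R,r]$, and that $R\le N(x,r)<\infty$. Then
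\[
N(y,r/R)\le\varepsilon N(x,r)\quad\text{for some }y\in E\text{ with }|y-x|\le r/2.
\]
\end{lemma}

\begin{proof}
Take counterexamples with $R=R_j\to\infty$. Rescale so that $x=0$, $r=1$ and $\sup_{B(0,2)}w_j=1$, and put $\tau_j=N(0,1)\ge R_j$. Along a subsequence the following hold.
\begin{itemize}
\item The coefficients converge in $W^{1,\infty}$ to a constant matrix.
\item The rescaled sets $E_j$ converge locally to a $d$-diffuse set $Z\ni0$.
\item $\tau_j^{-1}\log w_j\hto\phi$, and $\max_{|x|\le1}\phi\ge-1$.
\end{itemize}

Let $y\in E_j$ with $|y|\le1/2$. By assumption $N(y,1/R_j)>\varepsilon\tau_j$. By \eqref{eq:mon}, for large $j$ we have $N(y,\rho)\ge c\tau_j$ for all $\rho\in[4/R_j,1/4]$, where $c=\varepsilon/2C_0$. Summing over dyadic $\rho$, we obtain
\[
\phi(z)\le c'\log|z-y|+C\quad\text{for all } y\in Z\cap B(0,1/2),
\]
with $c'>0$. A linear change of variables turns the limit matrix into $I$. Then $\phi$ is $F$-subharmonic by Lemma \ref{l:carleman}, and the last inequality contradicts Lemma \ref{l:poles}.
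\end{proof}

\begin{lemma}\label{l:base}
For $\beta,N_0>0$ there is $R'$ with the following property. Suppose that $r\le1/R'$, that $E$ is $(d,\beta)$-diffuse at all radii in $[r/R',r]$, and that $N(x,r)\le N_0$. Then
\[
\sup_{B(x,r)}w\le R'\sup_{E\cap B(x,r)}w.
\]
\end{lemma}

\begin{proof}
Again take counterexamples and rescale, now so that $\sup_{B(0,1)}w_j=1$. In the case of gradients, subtract $u_j(0)$. A subsequence converges in $C^1_{\rm loc}(B(0,2))$ to a solution $u$ of an equation with constant coefficients. For this solution $w\not\equiv0$, and $w=0$ on $Z\cap B(0,1)$, where $Z\ni0$ is $d$-diffuse. Choose $z\in Z\cap B(0,1)$ at which the vanishing order $k\ge1$ of $w$ is minimal.

If $w=|u|$, some derivative $v$ of $u$ of order $k-1$ has $\nabla v(z)\ne0$, and $v=0$ on $Z$ near $z$. If $w=|\nabla u|$, some derivative $v$ of order $k-1$ has $\nabla^2v(z)\ne0$, and $\nabla v=0$ on $Z$ near $z$. In the second case the equation forces $\nabla^2v(z)$ to have rank at least two.

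In both cases $Z$ lies near $z$ in a smooth manifold of dimension $d$. This is impossible for a $d$-diffuse set.
\end{proof}

\subsection{Proof of Theorem \ref{th:diffuse}}
Assume (a). Take $R$ from Lemma \ref{l:drop} with $\varepsilon=1/2$, and $R'$ from Lemma \ref{l:base} with $N_0=R$. Let $r$ be small and $N(x,r)$ finite. Start from $x_0=x$ and put
\[
\rho_k=rR^{-k},\qquad B_k=B(x_k,\rho_k),\qquad N_k=N(x_k,\rho_k).
\]
As long as $N_k\ge R$, Lemma \ref{l:drop} provides $x_{k+1}\in E$ such that $B_{k+1}\subset B_k$ and $N_{k+1}\le N_k/2$. By \eqref{eq:low},
\[
\sup_{B_k}w\le e^{CN_k}\sup_{B_{k+1}}w.
\]
The process stops at the first $k$ with $N_k<R$, and the product of these factors is at most $e^{2CN(x,r)}$. Lemma \ref{l:base} in the last ball gives (b).

If (a) fails, there are $x_j\in E$, $r_j\to0$ and $d$-planes $V_j$ such that $E\cap B(x_j,r_j)$ lies within $r_j/j$ of $V_j$. Rescale to $x_j=0$, $r_j=1$. Along a subsequence, $V_j$ tends to a plane $V\ni0$, and the coefficients tend to a constant matrix $A_0$.

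The limit equation has a polynomial solution $P$ for which $w\not\equiv0$ and $w=0$ on $V$. If $d=n-1$, take a linear function. If $d=n-2$, take a product of two linear functions that vanish on $V$ and have $A_0$-orthogonal gradients. The solutions of the rescaled equations with boundary values $P$ on $\partial B(0,3)$ converge to $P$ in $C^1$ on $\overline{B(0,2)}$. They violate (b). \qed

\begin{remark}
Inequality \eqref{eq:main} holds for some sets of dimension zero. Let $E_0$ consist of the numbers in $[0,1]$ whose binary digits vanish outside the blocks $[k^3,k^3+k]$, $k\ge1$. Let $E$ be a similar copy of $E_0^n$ placed in $B$. It has dimension zero. With one $\beta$, it is $(n-1,\beta)$-diffuse at the radii in $[C2^{-k}\rho_k,\rho_k]$, where $\rho_k=c2^{-k^3}$.

Start from a large $k$. At each step apply Lemma \ref{l:drop} at radius $\rho_k$, with $\varepsilon=1/4C_0$, and then pass to radius $\rho_{k+1}$ by \eqref{eq:mon}. As long as $N_k\ge\max(R,4C_0)$, the doubling index is halved, and by \eqref{eq:low} the step costs a factor $e^{Ck^2N_k}$. Since $\sum k^22^{-k}<\infty$, the proof ends as before.
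\end{remark}

The usual lifting \cite{JL,BM} now gives a spectral inequality from sets of arbitrarily small dimension.

\begin{corollary}
Let $M$ be a closed connected $n$-manifold with a Lipschitz metric. Let $E$ be a nonempty compact set that is $(n-1)$-diffuse in some chart. Then every linear combination $f$ of Laplace eigenfunctions with eigenvalues at most $\lambda$ satisfies
\[
\sup_M|f|\le Ce^{C\sqrt\lambda}\sup_E|f|.
\]
\end{corollary}

\begin{proof}
We may assume that $f=\sum c_k\varphi_k$ is real. The function
\[
u=\sum c_k\varphi_k(x)\frac{\sinh(t\sqrt{\lambda_k})}{\sqrt{\lambda_k}}
\]
is harmonic on $M\times\R$, and $|\nabla u|=|f|$ at $t=0$. For $|t|\le2$ we have $|\nabla u|\le Ce^{C\sqrt\lambda}\sup_M|f|$. The set $E\times\{0\}$ is $(n-1)$-diffuse in $\R^{n+1}$. So Theorem \ref{th:diffuse} for gradients and the three spheres theorem give
\[
\sup_M|f|\le C\big(\sup_E|f|\big)^\gamma\big(e^{C\sqrt\lambda}\sup_M|f|\big)^{1-\gamma}.\qedhere
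\]
\end{proof}

\subsection{Proof of Theorem \ref{th:comp}}
Pass to a subsequence with $\phi_j\hto\phi$. Lemma \ref{l:carleman}, with $A_j=I$ and $b_j=\nabla\log\sigma$, shows that $\phi$ is $F$-subharmonic.

Let $\phi\not\equiv-\infty$. By Lemma \ref{l:convex}, $\sup\phi_j$ is bounded below on each fixed ball for large $j$. So the doubling index of $w_j$ in a fixed ball is $O(\tau_j)$. By \eqref{eq:remez}, on each compact set the measure of $\{\phi_j<-t\}$ is at most $Ce^{-ct}$. Since $\limsup\phi_j\le\phi$ pointwise, $\phi$ is finite almost everywhere. It remains to prove convergence in measure.

Let $\phi(x)>-\infty$ and $0<\varepsilon<1/2$. For all small $r$ we have $\phi<\phi(x)+\varepsilon^2$ on $\overline{B(x,2r)}$. So, for large $j$, the doubling index $N_j$ of $w_j$ satisfies
\begin{equation}\label{eq:small}
\sup_{B(x,r)}\phi_j>\phi(x)-\varepsilon^2,\qquad N_j(x,r)+1\le3\varepsilon^2\tau_j.
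\end{equation}
By \eqref{eq:remez}, the set $\{\phi_j<\phi(x)-\varepsilon\}$ occupies at most a fraction $2e^{-c/\varepsilon}$ of $B(x,r)$. Within this ball it contains $\{\phi_j<\phi-2\varepsilon\}$. The Vitali covering theorem gives
\[
\limsup_j|\{\phi_j<\phi-2\varepsilon\}|\le2e^{-c/\varepsilon}|B|.
\]
As $\varepsilon$ is arbitrary and $\limsup\phi_j\le\phi$, we conclude that $\phi_j\to\phi$ in measure. \qed

\subsection{The inequalities in Theorem \ref{th:two} (i) and (ii)}
Suppose that the inequality fails for some $\gamma$. Then there are solutions $u_j$ and numbers $\tau_j\to\infty$ such that
\[
w_j\le1\ \text{ in }B,\qquad w_j\le e^{-\tau_j}\ \text{ on }E_j,\qquad \sup_Kw_j\ge e^{-\gamma\tau_j}.
\]
In case (i), $E_j=E$. In case (ii), $E_j\subset E$ and $|E\setminus E_j|\to0$. Let $\phi$ be the limit given by Theorem \ref{th:comp}. Then $\phi\le0$ and $\max_K\phi\ge-\gamma$.

Take $x\in E$ in case (i), and $x\in E^*$ in case (ii). Suppose that $\phi(x)>-\infty$, and choose a small $r$ for which \eqref{eq:small} holds. In case (i) apply Theorem \ref{th:diffuse} in $B(x,r)$. In case (ii), $E_j$ fills half of $B(x,r)$ for large $j$, and we apply \eqref{eq:remez}. Either way,
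\[
\phi(x)-\varepsilon^2\le-1+C\varepsilon^2,
\]
with $C$ independent of $\varepsilon$. Hence $\phi(x)\le-1$.

So $\phi$ is admissible in \eqref{eq:omega}. This gives $\gamma\ge\omega(K,E)$ in case (i), and $\gamma\ge\omega(K,E^*)$ in case (ii), as required. The positivity of $\omega$ is proved in Section \ref{sec:end}.

\section{Solutions with a prescribed logarithm}

\subsection{Piecewise smooth subsolutions}
Let $\cS$ be the following class of functions on $\overline B$. A function belongs to $\cS$ if, near each point of $\overline B$, it is the maximum of finitely many smooth functions $\chi$ with $\nabla\chi\ne0$ and $F[\chi]>0$. Such functions are Lipschitz and are not constant on any ball. The class is closed under finite maxima.

\begin{lemma}\label{l:approx}
Let $\phi$ be finite, continuous and $F$-subharmonic near $\overline B$. Then $\phi$ is a uniform limit on $\overline B$ of functions from $\cS$.
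\end{lemma}

\begin{proof}
Put
\[
\Psi=\sup\{\psi\in\cS:\psi<\phi\text{ on }\overline B\}.
\]
This function is lower semicontinuous. By compactness it suffices to prove that $\Psi=\phi$.

\emph{Step 1: the boundary.} Let $z\in\partial B$ and $\varepsilon>0$. By \eqref{eq:radial}, the function
\[
\phi(z)-\varepsilon+a\big(|x-2z|^{-1}-1\big)
\]
belongs to $\cS$ for $a>0$. It is smaller than $\phi$ on $\overline B$ for large $a$. So $\Psi$ is bounded, and $\Psi=\phi$ on $\partial B$.

\emph{Step 2: $\Psi$ is a supersolution.} Suppose that $x_0\in B$, $\Psi(x_0)<\phi(x_0)$, and $\Psi-\chi$ has a local minimum $0$ at $x_0$ with $\nabla\chi(x_0)\ne0$. We claim that $F[\chi](x_0)\le0$.

If not, put $\tilde\chi=\chi-|x-x_0|^4+r^4/2$ with a small $r$. On $\overline{B(x_0,r)}$ we have $\tilde\chi<\phi$, $\nabla\tilde\chi\ne0$ and $F[\tilde\chi]>0$. On the boundary sphere $\tilde\chi<\Psi$, so $\tilde\chi<\psi$ there for some competitor $\psi$. Replacing $\psi$ by $\max(\psi,\tilde\chi)$ in the ball gives a competitor that exceeds $\Psi$ at $x_0$. This proves the claim.

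It follows that $\Psi$ is constant near any local minimum $x_0\in B$ with $\Psi(x_0)<\phi(x_0)$. Indeed, for small $\delta$ the function $\min(\Psi,\Psi(x_0)+\delta)$ is a supersolution in a full neighborhood of $x_0$. Formula \eqref{eq:radial} is linear in $G$, so the proof of Lemma \ref{l:convex} applies to the negative of this function.

\emph{Step 3: comparison.} Suppose that $\mu=\max(\phi-\Psi)>0$. Put $\hat\phi=\phi+\eta\phi^2$. Take $\eta>0$ and $z_0>0$ so small that $1+2\eta\phi>0$ near $\overline B$ and
\[
|\hat\phi(x+z)-\phi(x)|<\mu/4\quad\text{for } x\in\overline B,\ |z|<z_0.
\]
By \eqref{eq:chain}, there is $c>0$ such that $F[\chi]\ge c|\nabla\chi|^2$ wherever $\chi$ touches $\hat\phi$ from above with nonzero gradient. Consider the continuous function
\[
m(z)=\max_{y\in\overline B}\big(\hat\phi(y+z)-\Psi(y)\big),\qquad|z|<z_0.
\]
At every maximum point $y$ we have $\phi(y)-\Psi(y)\ge\mu/2$. In particular $y\in B$.

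Suppose first that $m$ is not constant. Then some smooth function $q$ touches $m$ from above at a point $z_1$ where $p=\nabla q(z_1)\ne0$. The function
\[
\hat\phi(x)-\Psi(y)-q(x-y)
\]
has an interior local maximum with $x-y=z_1$. The theorem on sums \cite[Theorem 3.2]{CIL} provides matrices $X\le Y$ such that $(p,X)$ is a limit of superjets of $\hat\phi$ at $x$, and $(p,Y)$ is a limit of subjets of $\Psi$ at $y$. Therefore
\[
0<c|p|^2\le F(p,X)\le F(p,Y)\le0,
\]
a contradiction.

Suppose now that $m$ is constant, and let $y$ be a maximum point for $m(0)$. For small $z$ we have $\hat\phi(y+z)\le\hat\phi(y)$ and $\Psi(y-z)\ge\Psi(y)$. By Lemma \ref{l:convex} and Step 2, both $\hat\phi$ and $\Psi$ are constant near $y$. So the set of maximum points is open and closed in $\overline B$ and does not meet $\partial B$. This is again a contradiction.
\end{proof}

\subsection{Construction of solutions}

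\begin{lemma}\label{l:real}
Let $\sigma\in C^\infty(\overline B)$ be positive, let $\psi\in\cS$, and let $m\ge1$. For all large $\tau$ there are $\sigma_\tau,u_\tau\in C^\infty(\overline B)$ such that $\dv(\sigma_\tau\nabla u_\tau)=0$ and
\[
\tau^{-C}e^{\tau\psi}\le|u_\tau|+|\nabla u_\tau|\le\tau^Ce^{\tau\psi}\quad\text{on }\overline B.
\]
Here $C=C(n)$, and $\sigma_\tau\to\sigma$ in $C^m(\overline B)$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Extend $\sigma$ smoothly past $\overline B$ and put $L=\dv(\sigma\nabla\,\cdot\,)$. An integer $k$ will be chosen in Step 4. Multiplicative constants may depend on $k$, $\sigma$ and $\psi$. The exponents $C$ and $C_\alpha$ of $\tau$ do not depend on $k$. The product $\zeta\cdot\zeta'$ of complex vectors is bilinear.

\emph{Step 1: complex phases.} Fix $x\in\overline B$, and let $\chi$ be one of the smooth pieces of $\psi$ with $\chi(x)=\psi(x)$. At $x$ put
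\[
p=\nabla\chi,\qquad H=\nabla^2\chi-\tfrac12F[\chi]\,I.
\]
Then $F(p,H)=0$. So there is $e\perp p$ with $|e|=|p|$ and
\begin{equation}\label{eq:trace}
Hp\cdot p+He\cdot e=0.
\end{equation}
By compactness, $|p|$, $|p|^{-1}$ and $|H|$ are bounded uniformly in $x$. There is also a uniform $c>0$ such that
\[
\psi(x+y)\ge\psi(x)+p\cdot y+\tfrac12Hy\cdot y+c|y|^2\quad\text{if }|y|\le c,\ x+y\in\overline B.
\]
The vector $\zeta=p+ie$ satisfies $\zeta\cdot\zeta=0$. By \eqref{eq:trace}, there is a real symmetric matrix $H'$, bounded uniformly in $x$, with $H'e=Hp$ and $H'p=-He$. Then $(H+iH')\zeta=0$.

The operator $\zeta\cdot\nabla$ maps the homogeneous polynomials of each degree onto those of the preceding degree, with a right inverse that is bounded uniformly in $x$. Solving degree by degree, we find a polynomial
\[
S(y)=\psi(x)+\zeta\cdot y+\tfrac12(H+iH')y\cdot y+O(|y|^3)
\]
such that $\nabla S\cdot\nabla S=O(|y|^{2k})$. For $|y|$ below a uniform bound and $x+y\in\overline B$,
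\begin{equation}\label{eq:phase}
\re S(y)\le\psi(x+y)-c|y|^2/2.
\end{equation}

\emph{Step 2: amplitudes.} Put $\mathcal T=2\sigma\nabla S\cdot\nabla+LS$. Then
\[
e^{-\tau S}L(e^{\tau S}a)=\tau^2\sigma(\nabla S\cdot\nabla S)a+\tau\mathcal Ta+La.
\]
Solving degree by degree again, we find polynomials $a_0,\dots,a_k$ such that
\[
\mathcal Ta_0=O(|y|^{2k}),\qquad\mathcal Ta_l+La_{l-1}=O(|y|^{2k}),\qquad a_l(0)=0\quad(l\ge1).
\]
We may prescribe $a_0(0)=1$. Alternatively, we may prescribe $a_0(0)=0$ and $\nabla a_0(0)=\xi$, for any $\xi\in\mathbb C^n$ with $\xi\cdot\zeta=0$. The real part $v$ of such a $\xi$ is arbitrary: take
\[
\xi=v+i|p|^{-2}\big((v\cdot p)e-(v\cdot e)p\big).
\]
Let $\eta$ be a fixed cutoff that equals $1$ near $y=0$ and is supported where \eqref{eq:phase} holds. Define
\[
b(x+y)=\re\Big(\eta(y)e^{\tau S(y)}\sum_{l=0}^k\tau^{-l}a_l(y)\Big).
\]
Write $b_{x,0}$ for the function obtained from the first choice of $a_0$. Write $b_{x,1},\dots,b_{x,n}$ for those obtained from the second, with $v$ running over the standard basis $e_1,\dots,e_n$. By \eqref{eq:phase}, each of them satisfies on $\overline B$
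\begin{equation}\label{eq:beam}
|\partial^\alpha b|\lesssim\tau^{|\alpha|}e^{\tau\psi},\qquad|\partial^\alpha Lb|\lesssim\tau^{|\alpha|+2-k}e^{\tau\psi}.
\end{equation}

For a function $b$ put $Jb=e^{-\tau\psi}(b,\nabla b)\in\R^{n+1}$. At the point $x$,
\[
Jb_{x,0}=(1,\tau p+O(1)),\qquad Jb_{x,i}=(0,e_i+O(1/\tau)).
\]
The functions $Jb_{x,i}$ have Lipschitz constants $O(\tau^2)$. Hence, for large $\tau$,
\begin{equation}\label{eq:det}
\det(Jb_{x,0},\dots,Jb_{x,n})\ge1/2\quad\text{within distance }\tau^{-4}\text{ of }x.
\end{equation}

\emph{Step 3: a random sum.} Let $x$ run over a $\tau^{-4}$-net of $\overline B$ with $O(\tau^{4n})$ points. Put
\[
U=\sum_x\sum_{i=0}^n t_{x,i}\,b_{x,i},
\]
where the $t_{x,i}$ are independent and uniformly distributed in $[-1,1]$. For large $\tau$, the Lipschitz constant of $JU$ is at most $\Lambda=\tau^{4n+3}$.

Fix $z\in\overline B$, and condition on all the coefficients except those of a nearest point of the net. By \eqref{eq:det}, the vector $JU(z)$ has a bounded density in $\R^{n+1}$. So $|JU(z)|\le2\delta$ with probability $O(\delta^{n+1})$. Sum this over a $(\delta/\Lambda)$-net of points $z$. The probability that $|JU|\le\delta$ somewhere on $\overline B$ is then $O(\delta\Lambda^n)$. Take $\delta=\Lambda^{-n}/\tau$.

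Thus there is a choice of coefficients for which $U$ and $f=LU$ satisfy
\begin{equation}\label{eq:U}
|U|+|\nabla U|\ge\tau^{-C}e^{\tau\psi},\quad
|\partial^\alpha U|\lesssim\tau^{C_\alpha}e^{\tau\psi},\quad
|\partial^\alpha f|\lesssim\tau^{C_\alpha-k}e^{\tau\psi}.
\end{equation}

\emph{Step 4: removing the error.} We first make the error divisible by the function. Put
\[
g=\frac f{2\sigma(U^2+|\nabla U|^2)},\qquad v=U(1-Ug).
\]
Since $f-2\sigma|\nabla U|^2g=2\sigma U^2g$, a direct computation gives
\[
Lv=UQ,\qquad Q=2\sigma Ug-2fg-4\sigma\nabla U\cdot\nabla g-ULg.
\]
By \eqref{eq:U}, $|\partial^\alpha g|\lesssim\tau^{C_\alpha-k}e^{-\tau\psi}$, with new exponents $C_\alpha$. We now fix $k$ so large that $Ug$ and $Q$ tend to zero in $C^{m+1}(\overline B)$. Then
\[
Lv=Vv,\qquad V=\frac Q{1-Ug}\to0\ \text{ in }C^{m+1}(\overline B).
\]
Let $\vartheta$ solve $L\vartheta=V\vartheta$ in $B$, with $\vartheta=1$ on $\partial B$. For large $\tau$ this problem has a unique smooth solution, and $\vartheta\to1$ in $C^m(\overline B)$ by the Schauder estimates. Finally,
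\[
\dv\big(\sigma\vartheta^2\nabla(v/\vartheta)\big)=\vartheta Lv-vL\vartheta=0.
\]
Take $\sigma_\tau=\sigma\vartheta^2$ and $u_\tau=v/\vartheta$. The function $u_\tau$ is $U$ times a factor that tends to $1$ in $C^1(\overline B)$. So the required bounds follow from \eqref{eq:U}.
\end{proof}

\subsection{Proof of Theorem \ref{th:conv}}
Let $\cS_0$ be a countable subset of $\cS$ that is dense in the uniform norm. For $\psi\in\cS_0$ and $j\ge1$, let $\G_{\psi,j}$ be the set of those $\sigma$ for which there are $\tau\ge j$ and a solution $u\in C^\infty(\overline B)$ of \eqref{eq:iso} such that
\begin{equation}\label{eq:unif}
\big|\tau^{-1}\log(|u|+|\nabla u|)-\psi\big|<1/j\quad\text{on }\overline B.
\end{equation}
This set is open, because the solution with given boundary values depends continuously on $\sigma$ in $C^1(\overline B)$. It is dense by Lemma \ref{l:real}. By Baire's theorem, $\G=\bigcap_{\psi,j}\G_{\psi,j}$ is a dense $G_\delta$ set.

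Fix $\sigma\in\G$ and $\psi\in\cS_0$, and let $u_j,\tau_j$ satisfy \eqref{eq:unif}. The interior estimate
\[
|\nabla u_j(x)|\le C\tau_j\sup_{B(x,1/\tau_j)}|u_j|
\]
shows that $\tau_j^{-1}\log|u_j|\hto\psi$. The same is true for the gradients. Otherwise, along a subsequence, $|\nabla u_j|\le e^{\tau_j(\psi(x)-\delta)}$ on a ball around some point $x$. Then $u_j$ differs from a constant by $O(e^{\tau_j(\psi(x)-\delta)})$ on this ball. This forces $\psi$ to be constant near $x$, which is impossible in $\cS$.

Now let $\phi\le0$ be $F$-subharmonic in $B$. For $k\ge3$ put
\[
\phi^{(k)}(x)=\max\big\{M\big((1-2/k)x,\,1/k\big),\ -k\big\}.
\]
These functions are defined near $\overline B$ and are nonpositive. They are $F$-subharmonic, being maxima of a constant and of a compact family of translated dilates of $\phi$. They are continuous, because $M(x,r)$ is continuous in $r$ by Lemma \ref{l:convex} and $M(x',r)\le M(x,r+|x-x'|)$. Also $\phi^{(k)}\hto\phi$.

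By Lemma \ref{l:approx}, each $\phi^{(k)}$ is within $1/k$ of a function from $\cS_0$. A diagonal choice gives solutions such that $\tau_j^{-1}\log w_j\hto\phi$ and $w_j\le e^{o(\tau_j)}$. It remains to divide $u_j$ by $e^{o(\tau_j)}$. \qed

\subsection{End of the proof of Theorem \ref{th:two}}\label{sec:end}
Let $\sigma\in\G$, let $E$ be compact, and let $\gamma>\omega(K,E)$. Choose $\phi$ that is admissible in \eqref{eq:omega} and has $\max_K\phi>-\gamma$. By Lemma \ref{l:convex}, there are an interior point $x$ of $K$ and a number $\gamma'<\gamma$ such that $\phi(x)>-\gamma'$. The solutions from Theorem \ref{th:conv} satisfy, for large $j$,
\[
\sup_Bw_j\le1,\qquad\sup_Ew_j\le e^{-(1-o(1))\tau_j},\qquad\sup_Kw_j\ge e^{-\gamma'\tau_j}.
\]
So \eqref{eq:main} fails, which proves (iii).

Finally, suppose that a nonempty compact set $E$ is $d$-diffuse or has positive measure. By Theorem \ref{th:diffuse} or by \eqref{eq:remez}, inequality \eqref{eq:main} holds with some $\gamma>0$ for any given $\sigma\in\G$. By (iii), $\omega(K,E)\ge\gamma>0$. This is the positivity claimed in (i). For (ii), apply it to a compact subset of $E^*$ of positive measure. \qed

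\end{document}
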